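\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{problem}[thm]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cert}{\mathcal{C}}
\newcommand{\Loc}{\mathcal{L}}

\title{Epimorphisms and the bounded cohomology of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every surjective group homomorphism induces an isometric embedding in bounded cohomology, in all degrees. It follows that the real bounded cohomology of a non-abelian free group is infinite dimensional in every degree $n\geq2$.
\end{abstract}

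\section{Introduction}

\subsection{Statement of the main result}

Bounded cohomology appeared in Johnson's work on Banach algebras \cite{Johnson} and became a geometric tool with Gromov's paper on simplicial volume \cite{Gromov}. It vanishes for amenable groups, and it is large for negatively curved ones. Yet its basic test case, the free group $F_2$ of rank two, has been understood only in low degrees.

We recall the definition. A \textbf{dual module} over a group $G$ is a dual Banach space $V=U^*$, with the action dual to a linear isometric action on $U$. Let $C_b^n(G;V)$ be the space of bounded $G$-equivariant maps $G^{n+1}\to V$, with the supremum norm and the differential
\[
(dc)(g_0,\ldots,g_{n+1})=\sum_{i=0}^{n+1}(-1)^i\,c(g_0,\ldots,\widehat{g_i},\ldots,g_{n+1}).
\]
The cohomology of this complex is the \textbf{bounded cohomology} $H_b^n(G;V)$. It carries the quotient seminorm, and dividing by the classes of seminorm zero gives the \textbf{reduced} bounded cohomology, a Banach space. We omit $V$ when it is $\R$ with the trivial action.

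Two long-standing questions are the subject of this paper. The first is whether $H_b^n(F_2)$ vanishes for $n\geq4$; see \cite{MonodICM,Frigerio,BucherMonod,Heuer}. The second goes back to Bouarich \cite{Bouarich}, see also \cite{FLM}: is the map $\pi^*:H_b^n(G)\to H_b^n(\Gamma)$ induced by an epimorphism $\pi:\Gamma\to G$ always injective? The table summarizes what we know of their history.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|c|}
\hline
 & $n=2$ & $n=3$ & all $n\geq4$\\
\hline
$H_b^n(F_2)\neq0$ & \cite{Johnson,Brooks} & \cite{Soma} & Theorem \ref{thm:free}\\
\hline
$\pi^*$ is injective, amenable kernel & \cite{Gromov,Ivanov} & \cite{Gromov,Ivanov} & \cite{Gromov,Ivanov}\\
\hline
$\pi^*$ is injective, arbitrary kernel & \cite{Bouarich} & Theorem \ref{thm:main} & Theorem \ref{thm:main}\\
\hline
$\pi^*$ is isometric, arbitrary kernel & \cite{Huber} & Theorem \ref{thm:main} & Theorem \ref{thm:main}\\
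\hline
\end{tabular}
\end{center}

Much of the evidence in higher degrees pointed towards vanishing. Bucher and Monod \cite{BucherMonod} and Heuer \cite{Heuer} showed that cup products of the standard classes in $H_b^2(F_2)$ are zero, and Amontova and Bucher \cite{AB} showed that these classes annihilate every class of positive degree. In the other direction, non-vanishing in degree four was announced in a preprint of Kastenholz \cite{Kastenholz}. We do not use it, and we know of no such claim in higher degrees.

Our main result holds for arbitrary discrete groups.

\begin{thm}\label{thm:main}
Let $\pi:\Gamma\to G$ be a surjective homomorphism and let $V$ be a dual module over $G$. For every $n\geq0$, the map
\[
\pi^*:H_b^n(G;V)\longrightarrow H_b^n(\Gamma;V)
\]
has a linear left inverse that does not increase the seminorm. In particular, $\pi^*$ is injective and isometric.
\end{thm}

Every group is a quotient of a free group, so this answers the first question too.

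\begin{thm}\label{thm:free}
For every $n\geq2$, both $H_b^n(F_2)$ and its reduced quotient have the dimension of the continuum. Moreover, there is a class in $H_b^2(F_2)$ all of whose cup powers are non-zero.
\end{thm}

Combining these theorems with known results, we obtain the following.

\begin{cor}\label{cor:more}
\mbox{}
\begin{enumerate}
\item If $G$ is acylindrically hyperbolic, then $H_b^n(G)$ is infinite dimensional for all $n\geq2$.
\item Every countable non-amenable group $G$ has a dual module $V$ with $H_b^n(G;V)\neq0$ for all $n\geq2$.
\item If $H_b^n(\Gamma)=0$ for all $n\geq1$, then the same holds for every quotient of $\Gamma$.
\item If $N$ is a normal subgroup of $\Gamma$, then every $\Gamma$-invariant class in $H_b^2(N)$ is the restriction of a class in $H_b^2(\Gamma)$.
\end{enumerate}
\end{cor}

By (2), the bounded cohomological dimension of a countable group is either $0$ or $\infty$. This settles a problem from Monod's address \cite{MonodICM}. Part (3) answers a question discussed in \cite{FLM}.

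\subsection{Discussion}\label{subsec:discussion}

The proof comes from symbolic dynamics. A subshift $X\subseteq A^G$ is \textbf{strongly irreducible} if there is a finite set $W\subseteq G$ with the following property: whenever $EW\cap E'W=\emptyset$, any two points of $X$ can be combined into a third one, agreeing with the first on $E$ and with the second on $E'$. Hochman \cite{Hochman} constructed such a subshift over $\Z^2$ with no periodic points. Its points are the configurations that admit a \emph{certificate}, an auxiliary structure which the configuration does not record, and gluing is carried out on the certificates.

An epimorphism provides a natural supply of certificates. Fix $\pi:\Gamma\to G$ with kernel $N$, and write $\Gamma_g=\pi^{-1}(g)$.
\begin{itemize}
\item A \textbf{certificate} is a map $s:G\to\Gamma$ with $s(g)\in\Gamma_g$ for all $g$. It need not be a homomorphism. We call the elements of $G$ \textbf{sites}, and write $\Cert$ for the set of certificates.
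\item The group $\Gamma$ acts on $\Cert$ by $(\gamma s)(g)=\gamma\, s(\pi(\gamma)^{-1}g)$. In particular, $N$ acts by multiplying all values of $s$ on the left by the same element.
\item A function on $\Cert$ is an \textbf{observable} if it is $N$-invariant and depends on only finitely many sites. We write $\Loc$ for the space of bounded real observables. It is $\Gamma$-invariant, because $N$ is normal.
\end{itemize}

Thus an observable sees the position of finitely many lifts relative to one another, and nothing more. A certificate fixed by $\Gamma$ modulo $N$ need not exist. We show that an invariant \emph{random} certificate always does, if randomness is understood in the finitely additive sense.

\begin{thm}\label{thm:cert}
There is a positive linear functional $m:\Loc\to\R$ with $m(1)=1$, such that $m(f\circ\gamma)=m(f)$ for all $f\in\Loc$ and $\gamma\in\Gamma$.
\end{thm}

Theorem \ref{thm:main} is obtained by evaluating a cochain of $\Gamma$ on this random certificate.

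Theorem \ref{thm:cert} also has a dynamical meaning. Let $G$ be countable, let $A$ be a finite set and let $\varphi:\Cert\to A$ be an observable. A certificate $s$ determines a configuration $x^s\in A^G$ by
\[
x^s(g)=\varphi(\gamma^{-1}s)\qquad\text{for any }\gamma\in\Gamma_g .
\]
Let $X_\varphi$ be the closure of $\{x^s\mid s\in\Cert\}$.

\begin{cor}\label{cor:subshift}
$X_\varphi$ is a strongly irreducible subshift, and it carries a $G$-invariant probability measure.
\end{cor}

Frisch, Seward and Zucker \cite{FSZ} asked whether a strongly irreducible subshift can fail to have an invariant measure. The corollary rules out all subshifts of the form $X_\varphi$; we do not settle their question in general. The measure cannot always be found on a finite orbit:

\begin{example}\label{example}
For $G=\Z^2$ and suitable $\Gamma$ and $\varphi$, the subshift $X_\varphi$ has no periodic points.
\end{example}

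The existence of such a strongly irreducible subshift is Hochman's theorem. We include the example only to show that our certificates can produce the same phenomenon as his.

\subsection{Ideas from the construction}

To prove Theorem \ref{thm:cert} we must choose random lifts of any finite set of sites. The choice must commute with translations, and it must be consistent when a site is deleted. There are two difficulties.

\begin{enumerate}
\item The obvious approach is to choose the lifts independently, by an equivariant family of distributions on the cosets $\Gamma_g$. Such a family includes an invariant mean on $N$. So this works only when $N$ is amenable, which is the classical case.

Instead, we list the sites as $w_0,\ldots,w_k$ and choose the \emph{increments} $s(w_{i-1})^{-1}s(w_i)$. The distribution of an increment will depend only on $w_{i-1}^{-1}w_i$, and translation invariance is then automatic.

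\item When a site is deleted, two consecutive increments are multiplied. Their product lies in the right coset, but it differs from the increment we would have chosen directly by an element of $N$ which we do not control.

Hochman meets a similar problem when a gluing moves one of the sites that witness aperiodicity to a place he cannot choose. His remedy, the coin-and-bucket lemma, is to enlarge the witness until no sequence of such moves can destroy it. Our remedy is analogous. Each increment is padded at both ends by a random element of $N$, so rich that \emph{anything} inserted between two pads leaves no trace in the distribution.
\end{enumerate}

The pad is a mean $e$ on $N$ satisfying
\[
e*\mu*e=e\qquad\text{for every mean }\mu\text{ on }N.
\]
This is a substitute for the invariance equation $\mu*e=e$, and unlike that equation it can be solved in every group.

What we take from \cite{Hochman} is the setting: strongly irreducible subshifts defined by an unrecorded certificate. No result of that paper is used. The existence of $e$ is a known fact about compact convex semigroups, in the tradition of Ellis \cite{Ellis}. Versions of it occur in Hamana's construction of injective envelopes \cite{Hamana}, in work of Marrakchi on von Neumann algebras \cite{Marrakchi}, and in work of Chernikov and Gannon on Keisler measures \cite{CG}. We give the proof in full.

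\subsection{Standing notation: means and the order of integration}

A \textbf{mean} on a set $Y$ is a positive linear functional $\mu$ on $\ell^\infty(Y)$ with $\mu(1)=1$. We write $\int d\mu(y)\,f(y)$ for $\mu(f)$. The set $M(Y)$ of means is convex and weak-* compact. For $Z\subseteq Y$ we identify $M(Z)$ with the set of means on $Y$ that give $Z$ full mass.

Fubini's theorem fails for means. In an expression
\[
\int d\mu_1(y_1)\cdots\int d\mu_k(y_k)\,f(y_1,\ldots,y_k)
\]
the rightmost integral is performed first, and \textbf{integrals are never interchanged}. The result is a mean on the product set. One can think of each variable as living on a much larger scale than those to its left.

\subsection{Organization of the paper}

Section \ref{sec:example} contains Example \ref{example}; it is not needed for the results on cohomology. In Section \ref{sec:absorb} we construct the pad $e$. Section \ref{sec:rank} contains a combinatorial lemma which lets us pass from free groups of large rank to $F_2$. In Section \ref{sec:main} we construct the random certificate, and in Section \ref{sec:bc} we apply it to bounded cohomology. Section \ref{sec:remarks} lists some open problems.

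\section{Example \ref{example}}\label{sec:example}

We first check the elementary half of Corollary \ref{cor:subshift}. The shift action is $(hx)(g)=x(h^{-1}g)$.

\begin{lem}\label{lem:SI}
$X_\varphi$ is a non-empty strongly irreducible subshift.
\end{lem}

\begin{proof}
The configuration $x^s$ is well defined because $\varphi$ is $N$-invariant, and
\begin{equation}\label{eq:equiv}
x^{\gamma s}=\pi(\gamma)\,x^s\qquad(\gamma\in\Gamma).
\end{equation}
Hence $X_\varphi$ is shift invariant. If $\varphi$ depends only on the sites in the finite set $W$, then $x^s(g)$ depends only on $s|_{gW}$. Suppose that $EW\cap E'W=\emptyset$. Given $s,s'\in\Cert$, let $t$ agree with $s$ on $EW$ and with $s'$ elsewhere. Then $x^t$ agrees with $x^s$ on $E$ and with $x^{s'}$ on $E'$. By compactness, the same gluing property holds in the closure.
\end{proof}

For the example, let $\Gamma$ be the integer Heisenberg group. It is generated by $a,b$ and a central element $c$ with $ab=bac$. Let $\pi$ send $a,b$ to the standard basis $u_1,u_2$ of $\Z^2$, so that $N=\langle c\rangle\cong\Z$. A certificate $s$ determines integers $k_1(v),k_2(v)$, for $v\in\Z^2$, by
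\[
s(v)^{-1}s(v+u_1)=ac^{k_1(v)},\qquad s(v)^{-1}s(v+u_2)=bc^{k_2(v)} .
\]
Computing $s(v)^{-1}s(v+u_1+u_2)$ in two ways gives
\[
k_1(v)+k_2(v+u_1)-k_1(v+u_2)-k_2(v)=-1 .
\]
Fix an irrational $\alpha\in(0,1)$ and let $\theta_i(v)$ be the fractional part of $\alpha k_i(v)$. Then
\[
x^s(v)=\alpha+\theta_1(v)+\theta_2(v+u_1)-\theta_1(v+u_2)-\theta_2(v)
\]
is an integer in $\{-1,0,1,2\}$. It is the configuration determined by the observable $\varphi(s)=x^s(0)$.

When we sum over an $\ell\times\ell$ square $Q$, the interior terms cancel, so
\[
\Bigl|\sum_{v\in Q}x(v)-\alpha\ell^2\Bigr|\leq2\ell
\]
for $x=x^s$, and hence for all $x\in X_\varphi$. Thus every point of $X_\varphi$ has average $\alpha$. A periodic point would have a rational average, so there are none.

\section{Absorbing means (a lemma on semigroups)}\label{sec:absorb}

\subsection{Definitions and main statement}

The \textbf{convolution} of two means $\mu,\nu$ on a group is the mean $\mu\nu$ given by
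\[
(\mu\nu)(f)=\int d\mu(x)\int d\nu(y)\,f(xy).
\]
We use the following properties, which are immediate from the definition.
\begin{itemize}
\item Convolution is associative: both $(\lambda\mu)\nu$ and $\lambda(\mu\nu)$ send $f$ to
\[
\int d\lambda(w)\int d\mu(x)\int d\nu(y)\,f(wxy).
\]
\item The point mass $\delta_1$ is an identity element.
\item For fixed $\nu$, the map $\mu\mapsto\mu\nu$ is affine and weak-* continuous. We make no continuity claim in the other variable.
\item If $\mu\in M(P)$ and $\nu\in M(Q)$ for subsets $P,Q$ of the group, then $\mu\nu\in M(PQ)$.
\end{itemize}

\begin{prop}\label{prop:absorb}
For every group $N$ there is a mean $e\in M(N)$ such that $e\mu e=e$ for all $\mu\in M(N)$. In particular, $ee=e$.
\end{prop}

\begin{proof}
Consider the non-empty compact convex sets $I\subseteq M(N)$ which are left ideals, meaning that $\mu I\subseteq I$ for all $\mu\in M(N)$. The whole of $M(N)$ is such a set. By compactness and Zorn's lemma there is a minimal one, which we denote by $I$.

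Fix $p\in I$. The map $q\mapsto qp$ is continuous and affine, and it sends $I$ into $I$ because $I$ is a left ideal containing $p$. By the Markov--Kakutani theorem it has a fixed point. Thus
\[
J=\{q\in I\mid qp=q\}
\]
is non-empty, and it is compact and convex. It is also a left ideal, since $qp=q$ implies $(\mu q)p=\mu q$. By minimality $J=I$. We have shown that
\[
qp=q\qquad\text{for all }p,q\in I .
\]
Now choose any $e\in I$. For $\mu\in M(N)$ we have $\mu e\in I$, so $e(\mu e)=e$. Taking $\mu=\delta_1$ gives $ee=e$.
\end{proof}

\subsection{Application to cosets}

Return to the epimorphism $\pi:\Gamma\to G$. Fix a mean $e$ on its kernel $N$ as in Proposition \ref{prop:absorb}, and view it as an element of $M(\Gamma)$. The next statement says that a padded lift does not remember which lift was padded.

\begin{prop}\label{prop:cosets}
For $g\in G$ and $\mu\in M(\Gamma_g)$, the mean $e\mu e\in M(\Gamma_g)$ depends only on $g$. Denoting it by $e_g$, we have
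\[
e_g\,e_h=e_{gh}\qquad\text{for all }g,h\in G .
\]
\end{prop}

\begin{proof}
Let $\mu,\nu\in M(\Gamma_g)$, choose $\gamma\in\Gamma_{g^{-1}}$, and set
\[
p=e\mu e,\qquad q=e\nu e,\qquad r=e\delta_\gamma e .
\]
The means $\mu e\delta_\gamma$ and $\delta_\gamma e\nu$ are supported on $N$. Therefore
\[
pr=e(\mu e\delta_\gamma)e=e,\qquad rq=e(\delta_\gamma e\nu)e=e ,
\]
and it follows that
\[
p=pe=p(rq)=(pr)q=eq=q .
\]
This proves the first assertion. For the second, take $\mu\in M(\Gamma_g)$ and $\nu\in M(\Gamma_h)$. Then $\mu e\nu\in M(\Gamma_{gh})$, so $e_ge_h=e(\mu e\nu)e=e_{gh}$.
\end{proof}

Thus, although $\pi$ need not split, it does split after $\Gamma$ is enlarged to the semigroup $M(\Gamma)$.

\section{Reducing the rank (some combinatorics)}\label{sec:rank}

Theorem \ref{thm:main} will produce classes on free groups of large finite rank. To move them to $F_2$ we use the following proposition. It is a special case of the extension theorem of Frigerio, Pozzetti and Sisto \cite{FPS}, but there is a short direct proof.

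\begin{prop}\label{prop:rank}
For every $k\geq1$ there is a free subgroup $H\leq F_2$ of rank $k$ such that the restriction $H_b^n(F_2)\to H_b^n(H)$ is surjective for all $n\geq1$.
\end{prop}

\begin{proof}
Let $\ell=2^{k+1}$ and $D=\{2,4,\ldots,2^k\}$. The differences of ordered pairs of distinct elements of $D$ are distinct integers in the interval $(-2^k,2^k)$, so they are distinct modulo $\ell$. Hence, for $0<j<\ell$, at most one $i\in D$ satisfies $i+j\in D$ modulo $\ell$.

Write $F_2=\langle a,b\rangle$, and let $K$ be the kernel of the homomorphism $F_2\to\Z/\ell\Z$ with $a\mapsto1$ and $b\mapsto0$. Then $K$ is free, with basis
\[
a^\ell,\qquad b_i=a^iba^{-i}\quad(0\leq i<\ell).
\]
Let $H=\langle b_i\mid i\in D\rangle$, and let $\rho:K\to H$ be the retraction that kills the other basis elements. For $0\leq j<\ell$ define
\[
\rho_j:H\to H,\qquad \rho_j(x)=\rho(a^jxa^{-j}).
\]
Since $\rho(a^\ell)=1$, we have $\rho_j(b_i)=\rho(b_{i+j\bmod\ell})$. So $\rho_0$ is the identity, while for $j\neq0$ the image of $\rho_j$ is cyclic or trivial. Amenable groups have no bounded cohomology in positive degrees, so $\rho_j^*=0$ on $H_b^n(H)$ for $j\neq0$.

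Define $\kappa:F_2\to K$ by $\kappa(xa^j)=x$, for $x\in K$ and $0\leq j<\ell$. It commutes with left multiplication by $K$. Given a cocycle $c\in C_b^n(H)$, set
\[
\widetilde c(x_0,\ldots,x_n)=\sum_{j=0}^{\ell-1}c\bigl(\rho\kappa(a^jx_0),\ldots,\rho\kappa(a^jx_n)\bigr).
\]
Each summand is bounded and satisfies the cocycle identity. It is unchanged if $a^j$ is replaced by another element of $Ka^j$, so the sum is really over $K\backslash F_2$, and $\widetilde c$ is $F_2$-invariant. For $x\in H$ we have $\kappa(a^jx)=a^jxa^{-j}$. Therefore the class of $\widetilde c$ restricts on $H$ to $\sum_j\rho_j^*[c]=[c]$.
\end{proof}

\section{Main construction}\label{sec:main}

In this section we prove Theorem \ref{thm:cert}. The means $e_g$ are those of Proposition \ref{prop:cosets}.

\subsection{Lifting an ordered list of sites}

Let $\mathbf w=(w_0,\ldots,w_k)$ be a list of distinct sites, and let $f\in\Loc$ depend only on these sites. We write $f$ as a function $f(s(w_0),\ldots,s(w_k))$ on $\Gamma_{w_0}\times\cdots\times\Gamma_{w_k}$. Put
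\[
g_i=w_{i-1}^{-1}w_i\qquad(1\leq i\leq k),
\]
choose $\gamma\in\Gamma_{w_0}$, and define
\begin{equation}\label{eq:mw}
m_{\mathbf w}(f)=\int de_{g_1}(y_1)\cdots\int de_{g_k}(y_k)\;f(\gamma,\ \gamma y_1,\ \gamma y_1y_2,\ \ldots,\ \gamma y_1\cdots y_k).
\end{equation}
For $k=0$ this means $f(\gamma)$. Observe that
\begin{itemize}
\item The variable $y_i$ ranges over $\Gamma_{g_i}$, so $\gamma y_1\cdots y_i\in\Gamma_{w_i}$, and the integrand is defined.
\item The integrand does not depend on the choice of $\gamma$. Indeed, another choice has the form $\eta\gamma$ with $\eta\in N$, and $f$ is $N$-invariant.
\item The functional $m_{\mathbf w}$ is linear and positive, and $m_{\mathbf w}(1)=1$.
\end{itemize}

\subsection{Deleting a site}

\begin{lem}\label{lem:delete}
Suppose that $k\geq1$ and that $f$ does not depend on the site $w_i$. Let $\mathbf w'$ be the list $\mathbf w$ with $w_i$ removed. Then $m_{\mathbf w}(f)=m_{\mathbf w'}(f)$.
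\end{lem}

\begin{proof}
There are three cases.
\begin{enumerate}
\item $i=k$. The integrand in \eqref{eq:mw} does not depend on $y_k$, so the innermost integral can be dropped.

\item $i=0$. Fix $y_1$. Since $\gamma y_1\in\Gamma_{w_1}$, the integral over $y_2,\ldots,y_k$ is the one defining $m_{\mathbf w'}(f)$, with $\gamma y_1$ as the initial lift. Its value does not depend on the initial lift, so the outermost integral is that of the constant $m_{\mathbf w'}(f)$.

\item $0<i<k$. The integrand depends on $y_i,y_{i+1}$ only through their product. Fix $y_1,\ldots,y_{i-1}$ and integrate over $y_{i+2},\ldots,y_k$. The result has the form $\Phi(y_iy_{i+1})$ for a bounded function $\Phi$ on $\Gamma_{g_ig_{i+1}}$. The next two integrals are adjacent and occur in the order used to define convolution. By Proposition \ref{prop:cosets},
\[
\int de_{g_i}(y_i)\int de_{g_{i+1}}(y_{i+1})\,\Phi(y_iy_{i+1})=\int de_{g_ig_{i+1}}(y)\,\Phi(y).
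\]
Since $g_ig_{i+1}=w_{i-1}^{-1}w_{i+1}$, integrating over the remaining variables gives $m_{\mathbf w'}(f)$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Definition of the random certificate}

Given $f\in\Loc$, choose a non-empty finite set $W$ of sites such that $f$ depends only on $W$. Define
\[
m(f)=\frac1{|W|!}\sum_{\mathbf w}m_{\mathbf w}(f),
\]
where $\mathbf w$ ranges over all orderings of $W$.

\begin{lem}
$m(f)$ does not depend on $W$. The functional $m$ is linear and positive, and $m(1)=1$.
\end{lem}

\begin{proof}
Removing a given site from a uniformly random ordering leaves a uniformly random ordering of the other sites. So, by Lemma \ref{lem:delete}, adding a site to $W$ does not change $m(f)$. Any two choices of $W$ therefore give the same value as their union. Two observables can be evaluated using a common $W$, so the other assertions follow from the corresponding properties of $m_{\mathbf w}$.
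\end{proof}

\begin{lem}
$m(f\circ\beta)=m(f)$ for all $f\in\Loc$ and $\beta\in\Gamma$.
\end{lem}

\begin{proof}
Let $h=\pi(\beta)$, and choose $W$ so that $f$ depends only on $hW$. Since $(\beta s)(hw)=\beta s(w)$, the observable $f\circ\beta$ depends only on $W$.

Let $\mathbf w$ be an ordering of $W$. The lists $\mathbf w$ and $h\mathbf w=(hw_0,\ldots,hw_k)$ have the same increments $g_i$. Hence formula \eqref{eq:mw} for $m_{\mathbf w}(f\circ\beta)$, with initial lift $\gamma$, coincides with the formula for $m_{h\mathbf w}(f)$, with initial lift $\beta\gamma$. Now average over $\mathbf w$.
\end{proof}

These two lemmas prove Theorem \ref{thm:cert}.

\begin{proof}[Proof of Corollary \ref{cor:subshift}]
Strong irreducibility is Lemma \ref{lem:SI}. Let $u$ be a locally constant real function on $X_\varphi$. By \eqref{eq:equiv}, the function $s\mapsto u(x^s)$ is $N$-invariant, so it belongs to $\Loc$. The map $u\mapsto m(s\mapsto u(x^s))$ is positive, linear and normalized, and thus it is integration against a Borel probability measure on $X_\varphi$. This measure is invariant by \eqref{eq:equiv} and Theorem \ref{thm:cert}.
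\end{proof}

\section{Bounded cohomology}\label{sec:bc}

\subsection{Proof of Theorem \ref{thm:main}}

Let $V=U^*$ be a dual module over $G$, on which $\Gamma$ acts through $\pi$. For a bounded observable $f:\Cert\to V$, define $m(f)\in V$ by
\[
\langle m(f),u\rangle=m\bigl(s\mapsto\langle f(s),u\rangle\bigr)\qquad(u\in U).
\]
This extension of $m$ is linear and $\Gamma$-invariant, it fixes constants, and $\|m(f)\|\leq\sup_s\|f(s)\|$. Since the action on $V$ is dual to an action on $U$, we also have $m(h\cdot f)=h\cdot m(f)$ for $h\in G$.

For $c\in C_b^n(\Gamma;V)$ set
\[
(Tc)(g_0,\ldots,g_n)=m\bigl(s\mapsto c(s(g_0),\ldots,s(g_n))\bigr).
\]
The function being averaged is an observable, because $c$ is $\Gamma$-equivariant and $N$ acts trivially on $V$. We check four properties.

\begin{itemize}
\item \textbf{Boundedness:} $\|Tc\|_\infty\leq\|c\|_\infty$.

\item \textbf{Equivariance:} Let $h\in G$ and $\beta\in\Gamma_h$, and put $f(s)=c(s(hg_0),\ldots,s(hg_n))$. Then
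\[
f(\beta s)=c(\beta s(g_0),\ldots,\beta s(g_n))=h\cdot c(s(g_0),\ldots,s(g_n)).
\]
Therefore
\[
(Tc)(hg_0,\ldots,hg_n)=m(f)=m(f\circ\beta)=h\cdot(Tc)(g_0,\ldots,g_n).
\]

\item \textbf{Compatibility with $d$:} We have $dT=Td$, because $m$ is linear and the same $m$ is used for every tuple of sites.

\item \textbf{Left inverse:} If $c=\pi^*c'$, then the function being averaged is the constant $c'(g_0,\ldots,g_n)$. So $T\pi^*c'=c'$.
\end{itemize}

Thus $T:C_b^\bullet(\Gamma;V)\to C_b^\bullet(G;V)$ is a cochain map of norm at most one with $T\pi^*=\mathrm{id}$. For every $\alpha\in H_b^n(G;V)$ we conclude that
\[
\|\alpha\|=\|T\pi^*\alpha\|\leq\|\pi^*\alpha\|\leq\|\alpha\| .
\]
This proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:free}}

Let $G$ be a finitely generated group, say with $k$ generators. Take $H\leq F_2$ as in Proposition \ref{prop:rank}, and an epimorphism $\pi:H\to G$. For $n\geq1$ and $\alpha\in H_b^n(G)$, choose $\widetilde\alpha\in H_b^n(F_2)$ whose restriction to $H$ is $\pi^*\alpha$. Restriction does not increase the seminorm, so Theorem \ref{thm:main} gives
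\begin{equation}\label{eq:lift}
\Bigl\|\sum_it_i\widetilde\alpha_i\Bigr\|\geq\Bigl\|\sum_it_i\alpha_i\Bigr\|
\end{equation}
for any finitely many classes $\alpha_i\in H_b^n(G)$ and real numbers $t_i$. It remains to choose $G$.

\subsubsection*{Dimension}

Fix $n\geq2$. There is a closed oriented hyperbolic $n$-manifold \cite{Borel}; let $\Lambda$ be its fundamental group. The volumes of geodesic simplices define a class $\omega\in H_b^n(\Lambda)$ which pairs non-trivially with the fundamental class \cite{Gromov}. In particular, $\|\omega\|>0$.

Let $G=\Lambda^r$, and let $\omega_1,\ldots,\omega_r$ be the pullbacks of $\omega$ under the coordinate projections. The restriction of $\sum_it_i\omega_i$ to the $j$-th factor is $t_j\omega$. So every non-trivial combination of the $\omega_i$ has positive seminorm, and by \eqref{eq:lift} the same holds for the $\widetilde\omega_i$.

Since $r$ is arbitrary, the reduced bounded cohomology of $F_2$ in degree $n$ is an infinite dimensional Banach space. Such a space has dimension at least the continuum. The reverse inequality holds, also for $H_b^n(F_2)$ itself, because $C_b^n(F_2)$ has the cardinality of the continuum.

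\subsubsection*{Cup powers}

Let $G$ be Thompson's group of dyadic piecewise linear homeomorphisms of the circle, which is finitely generated. By Ghys and Sergiescu \cite{GS}, no power of its Euler class vanishes in $H^\bullet(G;\R)$. The Euler class of a circle action is the image of a bounded class (see \cite{Frigerio}), so there is $\chi\in H_b^2(G)$ with $\chi^j\neq0$ for all $j\geq1$. The class $\widetilde\chi^{\,j}$ restricts on $H$ to $\pi^*(\chi^j)$, which is non-zero by Theorem \ref{thm:main}.\qed

\subsection{Proof of Corollary \ref{cor:more}}

Part (3) is immediate from Theorem \ref{thm:main}.

For part (4), let $G=\Gamma/N$. There is an exact sequence \cite[Chapter 12]{MonodBook}
\[
H_b^2(\Gamma)\longrightarrow H_b^2(N)^\Gamma\longrightarrow H_b^3(G)\xrightarrow{\ \pi^*\ }H_b^3(\Gamma),
\]
in which the first map is restriction. The last map is injective, so the first is onto.

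\subsubsection*{Acylindrically hyperbolic groups}

We use two known results.
\begin{itemize}
\item An acylindrically hyperbolic group $G$ contains a hyperbolically embedded subgroup isomorphic to $F_2\times K$, with $K$ finite \cite{DGO,Osin}.
\item If $H$ is hyperbolically embedded in $G$ and $n\geq2$, then every class in the kernel of the comparison map $H_b^n(H)\to H^n(H;\R)$ is the restriction of a class in $H_b^n(G)$ \cite{FPS}.
\end{itemize}
For $H=F_2\times K$ and $n\geq2$ we have $H^n(H;\R)=0$, so $H_b^n(G)$ maps onto $H_b^n(H)$. The latter contains $H_b^n(F_2)$, and part (1) follows from Theorem \ref{thm:free}.

\subsubsection*{Non-amenable groups}

For part (2) we induce classes from $F=F_2$, by the method of Monod and Shalom \cite{MonodShalom} (see also \cite{MonodICM}). Let $G$ be countable and non-amenable. By the theorem of Gaboriau and Lyons \cite{GL}, the groups $G$ and $F$ have essentially free measure-preserving actions on a standard probability space $(\Omega,P)$ such that almost every $F$-orbit is contained in a $G$-orbit. We ignore null sets from now on.

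Define $\tau(h,\xi)\in G$, for $h\in F$ and $\xi\in\Omega$, by $h\xi=\tau(h,\xi)\xi$. On $\Sigma=G\times\Omega$, with the product of counting measure and $P$, there are commuting measure-preserving actions
\[
g(x,\xi)=(gx,\xi),\qquad h(x,\xi)=(x\,\tau(h,\xi)^{-1},\,h\xi)\qquad(g\in G,\ h\in F).
\]
The first coordinate is a $G$-equivariant map $\psi:\Sigma\to G$. There is also a measurable $F$-equivariant map $\zeta:\Sigma\to F$. To see this, note that by freeness $h\mapsto\psi(h\sigma)$ is injective for each $\sigma\in\Sigma$. Enumerate $G$, let $\sigma_0$ be the point of $F\sigma$ with least first coordinate, and define $\zeta$ by $\sigma=\zeta(\sigma)\sigma_0$.

Let $V$ be the space of $F$-invariant functions in $L^\infty(\Sigma)$, with $(gv)(\sigma)=v(g^{-1}\sigma)$. It is weak-* closed and $G$-invariant, so it is a dual module. Define cochain maps $I:C_b^n(F)\to C_b^n(G;V)$ and $J:C_b^n(G;V)\to C_b^n(F)$ by
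\begin{align*}
(Ic)(g_0,\ldots,g_n)(\sigma)&=c\bigl(\zeta(g_0^{-1}\sigma),\ldots,\zeta(g_n^{-1}\sigma)\bigr),\\
(Jb)(h_0,\ldots,h_n)&=\int b\bigl(\psi(h_0^{-1}\sigma),\ldots,\psi(h_n^{-1}\sigma)\bigr)(\sigma)\,dP(\xi),
\end{align*}
where here and below the integrals are taken with $\sigma=(1,\xi)$.

The cochain $Jb$ is $F$-invariant for the following reason. Its integrand, as a function of $(h_0,\ldots,h_n,\sigma)$, is invariant under the action of $G$ on $\sigma$ and under the diagonal action of $F$. Moreover, $h(1,\xi)$ lies in the $G$-orbit of $(1,h\xi)$, and $F$ preserves $P$.

Put $\kappa_\sigma(h)=\zeta\bigl(\psi(h^{-1}\sigma)^{-1}\sigma\bigr)$. Then $\kappa_{g\sigma}=\kappa_\sigma$ and $\kappa_{h'\sigma}(h'h)=h'\kappa_\sigma(h)$, and
\[
(JIc)(h_0,\ldots,h_n)=\int c\bigl(\kappa_\sigma(h_0),\ldots,\kappa_\sigma(h_n)\bigr)\,dP(\xi).
\]
Consider the averaged prism operator
\[
(Sc)(h_0,\ldots,h_{n-1})=\sum_{i=0}^{n-1}(-1)^i\int c\bigl(h_0,\ldots,h_i,\kappa_\sigma(h_i),\ldots,\kappa_\sigma(h_{n-1})\bigr)\,dP(\xi).
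\]
Its integrands have the same two invariance properties, so $Sc$ is a bounded $F$-invariant cochain. The usual prism identity, integrated over $\xi$, gives $dS+Sd=JI-\mathrm{id}$. Hence $I$ induces an injection $H_b^n(F_2)\to H_b^n(G;V)$, and part (2) follows from Theorem \ref{thm:free}.\qed

\section{Concluding remarks and problems}\label{sec:remarks}

The classes we have produced are explicit, being built from volume cocycles. The proof that they survive is not, since it relies on Zorn's lemma. A class of positive seminorm is detected by an $\ell^1$-cycle, so one can ask:

\begin{problem}
Is there an explicit $\ell^1$-cycle of $F_2$ in degree four that pairs non-trivially with a bounded cocycle?
\end{problem}

Our argument needs the kernel to act trivially on the coefficients. It therefore says nothing about the regular representation.

\begin{problem}
Is $H_b^n(F_2;\ell^2(F_2))\neq0$ for all $n\geq4$?
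\end{problem}

We also used discreteness, in order to integrate arbitrary bounded functions one variable at a time.

\begin{problem}
Does Theorem \ref{thm:main} hold for the continuous bounded cohomology of locally compact groups?
\end{problem}

Finally, we return to the question of Frisch, Seward and Zucker \cite{FSZ}.

\begin{problem}
Does every strongly irreducible subshift over a countable group carry an invariant probability measure?
\end{problem}

In the subshifts $X_\varphi$, gluing is done by cutting and pasting certificates, and each symbol is read from a bounded part of the certificate. In a general strongly irreducible subshift, the symbols placed in the gap may depend on parts of the configuration that are arbitrarily far away. We do not know how to absorb this dependence.

\end{document}
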